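\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{eg}[theo]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Lodd}{\mathbb{L}^{\mathrm{odd}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Tlog}{T^{\mathrm{log}}}
\newcommand{\Klog}{K^{\mathrm{log}}}
\newcommand{\wlog}{}
\renewcommand{\wlog}[1]{}
\newcommand{\olog}{\omega^{\mathrm{log}}}
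\newcommand{\omod}{\omega^{\mathrm{mod}}}
\newcommand{\osnc}{\omega^{\mathrm{snc}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}

\title[A Quillen theorem for logarithmic cobordism]{A Quillen Theorem for Logarithmic Cobordism and Donaldson--Thomas Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guzman introduced a cobordism ring of simple normal crossings pairs $(X,D)$ in order to evaluate the zero dimensional logarithmic Donaldson--Thomas series. We compute logarithmic cobordism with integer coefficients, in all dimensions and over any quasi-projective base $Y$. The coefficient ring classifies formal group laws with an odd coordinate. It has $2$-torsion starting in dimension five, and two pairs have the same class exactly when they are oriented bordant together with their logarithmic tangent bundles. Imposing invariance under logarithmic modifications makes the coordinate a logarithm, and the theory becomes $\CH_*(Y)[t_1,t_2,\dots]$. The same quotient results from imposing the degeneration formula for all semistable degenerations. We deduce that every invariant of pairs with values in rational Chow groups which is additive under double point degenerations is a characteristic class. As an application, we lift the MacMahon formula for logarithmic Hilbert schemes of points from an identity of numbers to an identity of zero-cycles modulo rational equivalence.
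\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Let $X$ be a smooth projective complex threefold with a simple normal crossings (snc) divisor $D$, and put $\Tlog_X=T_X(-\log D)$ and $\Klog_X=K_X(D)$. Maulik and Ranganathan \cite{MR20} construct a logarithmic Hilbert scheme of points $\Hilb^n(X,D)$ with a virtual class of dimension zero. They conjectured a formula for the series
\[
\mathsf Z(X,D)=\sum_{n\geq0}\deg[\Hilb^n(X,D)]^{\vir}q^n
\]
in terms of the MacMahon function $M(q)=\prod_{n\ge1}(1-q^n)^{-n}$.

\begin{theo}[Guzman \cite{Gu}]\label{t:guzman}
We have $\mathsf Z(X,D)=M(-q)^{\int_Xc_3(\Tlog_X\otimes\Klog_X)}$.
\end{theo}

The case $D=\emptyset$ was conjectured in \cite{MNOP} and proved by Li \cite{Li} and by Levine--Pandharipande \cite{LP}, who also treated smooth $D$. The proofs in \cite{LP} and \cite{Gu} use degenerations. When a pair breaks into two pairs glued along a boundary divisor, $\mathsf Z$ breaks into a product. One is therefore led to ask for all the relations among varieties that such degenerations produce. Without boundary there is a complete answer.

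\begin{theo}[Levine--Pandharipande \cite{LP}, Levine--Morel \cite{LM}]\label{t:LP}
The group generated by smooth varieties projective over $Y$, modulo double point relations, is the algebraic cobordism group $\Omega_*(Y)$. The ring $\Omega_*(\pt)$ is the Lazard ring $\LL$, and $\Omega_*(Y)\otimes_\LL\ZZ=\CH_*(Y)$.
\end{theo}

For pairs, Guzman studies the question over a point and with rational coefficients. He finds a spanning set in dimension three and constructs numerical invariants. He also shows that one recovers $\LL\otimes\QQ$ after identifying each pair with its logarithmic modifications.

In this paper we prove the full logarithmic counterpart of Theorem \ref{t:LP}. Let $\olog_*(Y)$ be the abelian group generated by snc pairs projective over $Y$, modulo logarithmic double point relations (Definition \ref{d:main}). Let $\bar u$ be the inverse of $u$ for the universal formal group law, and let $\Lodd$ be the quotient of $\LL$ by the coefficients of $u+\bar u$. Take variables $\bt=(t_1,t_2,\dots)$ with $\deg t_i=i$, and let $\tau$ be the multiplicative characteristic class attached to the series $\tau(u)=1+t_1u+t_2u^2+\cdots$.

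\begin{theo}\label{t:A}
For every quasi-projective scheme $Y$, the rule $[f\colon X\to Y,D]\mapsto f_*\tau(\Tlog_X)$ defines an isomorphism
\[
\olog_*(Y)\;\cong\;\bigl(\Omega_*(Y)\otimes_\LL\Lodd\bigr)[\bt].
\]
\end{theo}

Over a point this gives a presentation of the ring and a topological classification of pairs.

\begin{theo}\label{t:B}
The ring $\olog_*=\olog_*(\pt)$ is generated by toric pairs, and
\[
\olog_*\;\cong\;\ZZ[\,x_i\ (i\neq2^k-1),\ t_1,t_2,\dots]\,/\,(2x_i: i\text{ odd}),\qquad\deg x_i=i.
\]
Two projective snc pairs have the same class if and only if their underlying manifolds, equipped with their logarithmic tangent bundles, have the same class in the oriented bordism group $MSO_*(BU)$.
\end{theo}

There are two natural ways to impose more relations. Let $\omod_*(Y)$ be the quotient of $\olog_*(Y)$ in which a pair is identified with its blow-ups along boundary strata. Let $\osnc_*(Y)$ be the quotient in which the general fiber of \emph{any} semistable degeneration equals the sum of the components of the special fiber.

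\begin{theo}\label{t:C}
The two quotients coincide, and $[f\colon X\to Y,D]\mapsto f_*(\tau(\Tlog_X)\cap[X])$ defines an isomorphism
\[
\omod_*(Y)=\osnc_*(Y)\;\cong\;\CH_*(Y)[\bt].
\]
\end{theo}

Thus integral Chow groups are themselves a cobordism theory of pairs. For an invariant that is additive under double point degenerations, logarithmic birational invariance is equivalent to additivity under all semistable degenerations. Over a point, logarithmic Chern numbers are complete invariants of $\omod_*$, and they satisfy no congruences. In particular, the isomorphism with the theory without boundary found in \cite{Gu} holds only rationally.

Having an arbitrary base $Y$ lets us classify invariants whose values are cycles. Write $D_1,\dots,D_r$ for the components of $D$ and put $\delta_{m}=\sum_iD_i^{m}$.

\begin{theo}\label{t:D}
Fix $0\le d\le n$. Suppose that each projective snc pair of dimension $n$ is assigned a class $\xi(X,D)\in\CH_d(X)_\QQ$, compatibly with isomorphisms and disjoint unions. Suppose that for each logarithmic double point degeneration, $\xi$ satisfies the double point relation in the rational Chow group of the total space. Then
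\[
\xi(X,D)=Q\bigl(c_1(\Tlog_X),c_2(\Tlog_X),\dots;\delta_2,\delta_4,\dots\bigr)\cap[X]
\]
for a unique polynomial $Q$ with rational coefficients, homogeneous of weighted degree $n-d$.
\end{theo}

We apply this to Donaldson--Thomas theory. Pull the virtual class of $\Hilb^n(X,D)$ back to the universal subscheme and push it forward to $X$. The result is a class $z_n(X,D)\in\CH_0(X)_\QQ$, which records where the virtually counted subschemes lie.

\begin{theo}\label{t:E}
For every projective snc threefold pair we have, in $\CH_0(X)_\QQ[[q]]$,
\[
\sum_{n\geq1}z_n(X,D)q^n=\mathsf Z(X,D)\cdot\Bigl(q\frac{d}{dq}\log M(-q)\Bigr)\cdot c_3(\Tlog_X\otimes\Klog_X)\cap[X].
\]
\end{theo}

Theorem \ref{t:guzman}, which we use in the proof, is the degree of this identity. The group $\CH_0(X)_\QQ$ is infinite dimensional whenever $h^{2,0}(X)$ or $h^{3,0}(X)$ is nonzero, so in general the degree sees only a small part of it. Our methods concern additive invariants. They do not apply to nonzero curve classes, where the degeneration formula involves a gluing pairing.

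The main idea is to collect the classes of all $\PP^1$-bundles with one boundary section into a power series $e(u)$, and to regard
\[
\ell(u)=\frac{u}{1-ue(u)}
\]
as a new coordinate on the formal group of algebraic cobordism. We show that the logarithmic double point relations say exactly that $\ell$ is \emph{odd}, meaning $\ell(\bar u)=-\ell(u)$. Invariance under modifications says exactly that $\ell$ is a \emph{logarithm} of the formal group law. These are analogues of Quillen's theorem \cite{Qu} on complex cobordism. A Landweber--Novikov operation converts them into Theorems \ref{t:A} and \ref{t:C}.

\subsection{Earlier work}
We take three constructions from \cite{Gu}: the map from the theory without boundary, the exchange of boundary components for line bundles by deformation to the normal cone, and the projective bundle which measures the effect of a modification. Proposition \ref{p:cap} is in the spirit of the theorem of Lee--Pandharipande \cite{LeeP} on cobordism of bundles. Formal group laws with $\bar u=-u$ are familiar in topology. See Araki \cite{Ar} for the kernel of $MU_*\to MSO_*$, and Baker--Morava \cite{BM} for the situation away from $2$. We claim no novelty for the algebra of Proposition \ref{p:odd}. For $D=\emptyset$, the closest work to Theorem \ref{t:E} that we know is Nesterov's universality theorem for tautological integrals \cite{Ne}, which is cohomological and is proved by wall-crossing.

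\section{The logarithmic cobordism groups $\olog_*(Y)$}

All varieties and schemes are quasi-projective over $\mathbb C$.

\subsection{Algebraic cobordism}
For smooth $X$ we use the ring $\Omega^*(X)$, with unit $[X]$, and we write $\int_X$ for push-forward to a point. A smooth divisor $E$ has class $c_1(\cO(E))$. First Chern classes of tensor products are governed by the universal formal group law
\[
F(u,v)=u+v+uv\,G(u,v)=u+v+\sum_{i,j\ge1}a_{ij}u^iv^j,\qquad\deg a_{ij}=i+j-1.
\]
The letter $\Pi$ denotes a product of projective spaces. Besides Theorem \ref{t:LP}, we use three standard facts.

\smallskip
\noindent($\Omega$1) The group $\Omega_*(Y\times\Pi)$ is spanned by the classes $x\times[\Pi']$, where $x\in\Omega_*(Y)$ and $\Pi'\subset\Pi$ is a product of linear subspaces. This follows from the projective bundle formula \cite[\S3.5]{LM}.

\smallskip
\noindent($\Omega$2) A series $g(u_1,\dots,u_r)$ over an $\LL$-algebra can be evaluated on the hyperplane classes of $\Pi=\PP^{m_1}\times\dots\times\PP^{m_r}$. The system $\int_\Pi\prod_k u_k^{i_k}=\prod_k[\PP^{m_k-i_k}]$ is unitriangular. Hence the integrals $\int_\Pi g$, for all $\Pi$, can be prescribed arbitrarily, they determine $g$, and they generate the same ideal as the coefficients of $g$.

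\smallskip
\noindent($\Omega$3) Put $\gamma(u)=u/\tau(u)$. The total Landweber--Novikov operation \cite[\S4.1]{LM}, in its tangential form, is a $\ZZ[\bt]$-linear endomorphism $S$ of $\Omega_*(Y)[\bt]$. It commutes with projective push-forwards and external products, and it satisfies
\[
S[f\colon X\to Y]=f_*\tau(T_X),\qquad S(c_1(N)\cap x)=\gamma(c_1(N))\cap S(x).
\]

\subsection{Logarithmic cobordism}
A \emph{pair over $Y$} is a smooth variety $X$ with a reduced snc divisor $D$, possibly empty, and a projective morphism $X\to Y$. We form the free abelian group on isomorphism classes of connected pairs over $Y$, graded by dimension. A disconnected pair is identified with the sum of its components.

\begin{defn}\label{d:main}
A \emph{semistable degeneration over $Y$} consists of a smooth variety $W$, a projective morphism $W\to Y\times\PP^1$ with $W$ flat over $\PP^1$, an effective divisor $\cD\subset W$, and a point $\zeta\neq0$ of $\PP^1$. We require that $W_\zeta$ be smooth and that $\cD+W_0+W_\zeta$ be a reduced snc divisor. Write $W_0=A_1+\dots+A_m$ with each $A_i$ smooth, possibly disconnected or empty. Put $\partial W_\zeta=\cD|_{W_\zeta}$ and $\partial A_i=(\cD+\sum_{k\ne i}A_k)|_{A_i}$. The associated relation is
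\begin{equation}\label{e:rel}
[W_\zeta,\partial W_\zeta]=\sum_{i=1}^m[A_i,\partial A_i].
\end{equation}
If $m=2$ we speak of a \emph{logarithmic double point degeneration}. The group $\olog_*(Y)$ is the quotient by the relations with $m=2$, and $\osnc_*(Y)$ is the quotient by all relations \eqref{e:rel}. The group $\omod_*(Y)$ is the quotient of $\olog_*(Y)$ by the relations $[X',D']=[X,D]$, where $X'$ is the blow-up of $X$ along an intersection of components of $D$ and $D'$ is the reduced total transform of $D$.
\end{defn}

As in \cite{LP}, nothing is required of the remaining fibers of $W$. We read \cite[Definition 2.1]{Gu} with this convention, which is the one used for the comparison with \cite{LP} in \cite[Proposition 3.2]{Gu}. Guzman's two rings are then $\olog_*(\pt)\otimes\QQ$ and $\omod_*(\pt)\otimes\QQ$.

Products of pairs make $\Lambda:=\olog_*(\pt)$ a commutative ring and $\olog_*(Y)$ a $\Lambda$-module. Projective morphisms of bases induce push-forwards.

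For a line bundle $N$ on a smooth variety $Z$, let $\pi\colon P(N)\to Z$ be the projective completion of its total space. The zero section $\sigma_0$ has normal bundle $N$, and the section at infinity $\sigma_\infty$ has normal bundle $N^{-1}$. We call $\Cp(Z;N)=(P(N),\sigma_\infty)$ a \emph{cap}. More generally, $\Cp(Z;N_1,\dots,N_r)$ is the fiber product over $Z$ of the $P(N_i)$, with the $r$ divisors at infinity as its boundary.

\begin{eg}
Let $D+E$ be a reduced snc divisor on $X$, where $E$ is smooth with normal bundle $N$. The deformation to the normal cone $\Bl_{E\times0}(X\times\PP^1)$, with $\cD$ the preimage of $D\times\PP^1$, gives
\begin{equation}\label{e:cone}
[X,D]=[X,D+E]+[P(N),\sigma_\infty+\pi^{-1}(D\cap E)].
\end{equation}
Now let $N$ be a line bundle on any pair $(Z,B)$ over $Y$, and take $X=P(N)$. The choices $(D,E)=(\emptyset,\sigma_\infty)$ and $(D,E)=(\sigma_\infty+\pi^{-1}B,\sigma_0)$ give
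\begin{gather}
[P(N),\emptyset]=[\Cp(Z;N)]+[\Cp(Z;N^{-1})],\label{e:twocaps}\\
[P(N),\sigma_0+\sigma_\infty+\pi^{-1}B]=0.\label{e:tube}
\end{gather}
\end{eg}

\begin{prop}[{cf.\ \cite[Proposition 3.2]{Gu}}]
The rule $[X]\mapsto[X,\emptyset]$ defines a homomorphism $\kappa\colon\Omega_*(Y)\to\olog_*(Y)$, compatible with products and push-forwards.
\end{prop}

\begin{proof}
By Theorem \ref{t:LP}, the relations in $\Omega_*(Y)$ are $[W_\zeta]=[A]+[B]-[P(N)]$. Here $W$ is a double point degeneration with $\cD=\emptyset$ and $W_0=A+B$, and $N$ is the normal bundle of $E=A\cap B$ in $A$. The normal bundle of $E$ in $B$ is $N^{-1}$. By \eqref{e:rel} and \eqref{e:cone},
\[
[W_\zeta,\emptyset]=[A,\emptyset]-[\Cp(E;N)]+[B,\emptyset]-[\Cp(E;N^{-1})].
\]
Now apply \eqref{e:twocaps}.
\end{proof}

In particular $\Lambda$ is an $\LL$-algebra. We also write $\kappa$ for the $\Lambda$-linear extension $\Omega_*(Y)\otimes_\LL\Lambda\to\olog_*(Y)$.

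\section{Generators for $\olog_*(Y)$}

By ($\Omega$2) there is a unique series $\varepsilon(u)=\sum_{i\ge0}\varepsilon_iu^i$, with $\varepsilon_i\in\Lambda_{i+1}$, such that
\begin{equation}\label{e:eps}
[\Cp(\PP^m;\cO(1))]=\int_{\PP^m}\varepsilon(u)\qquad\text{for all }m\geq0.
\end{equation}
We show that this one series computes every cap, and then every pair.

\begin{prop}\label{p:cap}
Let $Z$ be smooth, let $f\colon Z\to Y$ be projective, and let $N_1,\dots,N_r$ be line bundles on $Z$. Then in $\olog_*(Y)$,
\[
[\Cp(Z;N_1,\dots,N_r)]=\kappa f_*\prod_{i=1}^r\varepsilon(c_1(N_i)).
\]
\end{prop}

\begin{proof}
We begin with a reduction. Let $M_1,\dots,M_r$ be line bundles on $\Pi$, and let $g$ be a series over $\Lambda$ in the hyperplane classes. Suppose that $[\Cp(\Pi';M_1,\dots,M_r)]=\int_{\Pi'}g$ for every product of linear subspaces $\Pi'\subset\Pi$. We claim that for every morphism $h\colon Z\to\Pi$,
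\begin{equation}\label{e:red}
[\Cp(Z;h^*M_1,\dots,h^*M_r)]=\kappa f_*h^*g.
\end{equation}
Given a pair or a degeneration over $Y\times\Pi$, we may pull back the $(\PP^1)^r$-bundle defined by the $M_i$ and add its divisors at infinity to the boundary. This produces a pair or a degeneration over $Y$, so it defines a homomorphism $\olog_*(Y\times\Pi)\to\olog_{*+r}(Y)$. Composing with $\kappa$, we see that the left side of \eqref{e:red} is the value at $[Z\to Y\times\Pi]$ of a homomorphism on $\Omega_*(Y\times\Pi)$. The right side is the value of the homomorphism $y\mapsto\kappa\,\mathrm{pr}_{Y*}(g\cap y)$. Both send $x\times[\Pi']$ to $\kappa(x)\int_{\Pi'}g$. The claim follows from ($\Omega$1).

Together with \eqref{e:eps}, the claim proves the proposition when $r=1$ and $N_1$ is globally generated. Next, use ($\Omega$2) to define $\tilde\varepsilon(u,v)$ by
\[
[\Cp(\PP^a\times\PP^b;\cO(1,-1))]=\int_{\PP^a\times\PP^b}\tilde\varepsilon(u,v)\qquad\text{for all }a,b.
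\]
If $N'$ and $N''$ are globally generated, the claim gives
\begin{equation}\label{e:diff}
[\Cp(Z;N'\otimes N''^{-1})]=\kappa f_*\tilde\varepsilon(c_1(N'),c_1(N'')).
\end{equation}
Take $Z=\PP^a\times\PP^b$, $N'=\cO(1,1)$ and $N''=\cO(0,1)$. Since $\cO(1,0)$ is globally generated, we get $\int_Z\tilde\varepsilon(F(u,v),v)=\int_Z\varepsilon(u)$ for all $a,b$. By ($\Omega$2) the integrands agree, so $\tilde\varepsilon(u,v)=\varepsilon(F(u,\bar v))$. Every line bundle on a quasi-projective variety is a ratio of globally generated ones. Thus \eqref{e:diff} proves the case $r=1$.

In general, write $N_i=h_i^*M_i$, where $h_i\colon Z\to\Pi_i$ maps to a product of two projective spaces and $M_i=\cO(1,-1)$. Over a product $\prod_i\Pi'_i\subset\prod_i\Pi_i$, the multiple cap is the product of the pairs $\Cp(\Pi_i';M_i)$. By the case $r=1$, the hypothesis of the claim holds with $g=\prod_i\varepsilon(c_1(M_i))$.
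\end{proof}

\begin{prop}\label{p:gen}
Let $(X,D)$ be a pair with structure map $f\colon X\to Y$. Let $D_1,\dots,D_r$ be the components of $D$, and put $u_i=c_1(\cO(D_i))$. Then
\[
[X,D]=\kappa f_*\prod_{i=1}^r\bigl(1-u_i\varepsilon(u_i)\bigr).
\]
\end{prop}

\begin{proof}
For disjoint subsets $J,K\subset\{1,\dots,r\}$, put $D_J=\bigcap_{i\in J}D_i$. Let $C(J,K)$ be the class of the pair obtained from $\Cp(D_J;\cO(D_i),\,i\in J)$ by adding to its boundary the preimages of the $D_k$ with $k\in K$. For $k\notin J\cup K$, apply \eqref{e:cone} with $E$ the preimage of $D_k$. This gives
\[
C(J,K\cup\{k\})=C(J,K)-C(J\cup\{k\},K).
\]
By induction, $[X,D]=C(\emptyset,\{1,\dots,r\})=\sum_J(-1)^{|J|}C(J,\emptyset)$. The class of $D_J$ in $\Omega^*(X)$ is $\prod_{i\in J}u_i$. So Proposition \ref{p:cap} gives $C(J,\emptyset)=\kappa f_*\prod_{i\in J}u_i\varepsilon(u_i)$, and we sum over $J$.
\end{proof}

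\section{Proof of the logarithmic Quillen theorem}

We now find all relations among the $\varepsilon_i$. Let $\ell(u)\in\ZZ[\bt][[u]]$ be the compositional inverse of $\gamma(u)=u/\tau(u)$. Define $\varphi(u)$ and $e(u)=\sum_{i\ge0}e_iu^i$ by
\[
\varphi(u)=\frac{u}{\ell(u)}=1-ue(u).
\]
Modulo decomposable elements we have $e_i\equiv t_{i+1}$, so the $e_i$ are polynomial generators of $\ZZ[\bt]$. Put
\[
p(u)=-G(u,\bar u),\qquad\rho(u)=e(u)+e(\bar u)-p(u).
\]
The equation $F(u,\bar u)=0$ says that $u+\bar u=u\bar u\,p(u)$. It follows that
\begin{equation}\label{e:odd}
\ell(u)+\ell(\bar u)=-\ell(u)\ell(\bar u)\rho(u).
\end{equation}
Let $I\subset\LL[\bt]$ be the ideal generated by the coefficients of $\rho$, and set $R=\LL[\bt]/I$. The series $\ell(u)\ell(\bar u)$ is $u^2$ times a unit, so $I$ is also generated by the coefficients of $\ell(u)+\ell(\bar u)$. Thus $R$ is the universal ring carrying a formal group law and an odd coordinate $\ell(u)=u+O(u^2)$.

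The following is a special case of Quillen's formula for projective bundles.

\begin{lem}\label{l:P1}
For $N=\cO(1)$ on $\PP^m$ we have $[P(N)]=\int_{\PP^m}p(u)$ in $\LL$.
\end{lem}

\begin{proof}
Work over $\PP^{m+1}$, and let $s_0,s_\infty$ be the classes of the two sections. We have $\cO(\sigma_0)=\cO(\sigma_\infty)\otimes\pi^*N$, so $s_0=u+s_\infty(1+uG(s_\infty,u))$. The class $s_\infty$ restricts to $\bar u$ on $\sigma_\infty$. Pushing forward gives $1=u\,\pi_*1+1-up(u)$. Now integrate over $\PP^{m+1}$.
\end{proof}

By \eqref{e:twocaps}, Proposition \ref{p:cap} and Lemma \ref{l:P1}, the series $\varepsilon(u)+\varepsilon(\bar u)-p(u)$ has integral zero on each $\PP^m$. It therefore vanishes. Hence $e_i\mapsto\varepsilon_i$ defines a homomorphism of $\LL$-algebras $R\to\Lambda$. Together with $\kappa$, it gives a map
\[
\Psi\colon\Omega_*(Y)\otimes_\LL R\longrightarrow\olog_*(Y).
\]

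\begin{theo}\label{t:quillen}
The map $\Psi$ is an isomorphism. In the notation of Proposition \ref{p:gen}, its inverse is
\[
\Phi[X,D]=f_*\prod_i\varphi(u_i).
\]
In particular $\Lambda\cong R$ classifies formal group laws with an odd coordinate.
\end{theo}

\begin{proof}
If $uv=0$, then $\varphi(F(u,v))=\varphi(u+v)=\varphi(u)\varphi(v)$. So $\Phi[X,D]$ may be computed from any decomposition of $D$ into smooth divisors, connected or not.

We check that $\Phi$ respects a double point relation with $W_0=A+B$. Let $a,b\in\Omega^*(W)$ be the classes of $A$ and $B$. The class of $W_\zeta$ is $F(a,b)$. Let $\varphi_\cD$ be the product of the classes $\varphi(c_1(\cO(\cD_i)))$ over the components $\cD_i$ of $\cD$. Applying $\Phi$ to the difference of the two sides of \eqref{e:rel} gives the push-forward to $Y$ of
\[
\varphi_\cD\cdot\bigl(F(a,b)-a\varphi(b)-b\varphi(a)\bigr)=\varphi_\cD\cdot ab\,\bigl(G(a,b)+e(a)+e(b)\bigr).
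\]
Multiplication by $ab$ is restriction to $A\cap B$ followed by push-forward. On $A\cap B$ the bundle $\cO(A+B)$ is trivial, so $b=\bar a$ there. The last factor thus restricts to $\rho(a)$, which is zero over $R$. Hence $\Phi$ is well defined.

Proposition \ref{p:gen} says that $\Psi\Phi=\mathrm{id}$. The map $\Phi$ is compatible with products, and $\Phi\kappa(x)=x\otimes1$ for $x\in\Omega_*(Y)$. To prove $\Phi\Psi=\mathrm{id}$, it remains to see that $\Phi(\varepsilon_i)=e_i$. By Lemma \ref{l:P1},
\[
\Phi[\Cp(\PP^m;\cO(1))]=\int_{P(\cO(1))}\bigl(1-s_\infty e(s_\infty)\bigr)=\int_{\PP^m}\bigl(p(u)-e(\bar u)\bigr)=\int_{\PP^m}e(u).
\]
We conclude by \eqref{e:eps} and ($\Omega$2).
\end{proof}

To deduce Theorem \ref{t:A}, we rewrite the group law in the coordinate $\ell$:
\[
F^\ell(x,y)=\ell\bigl(F(\gamma(x),\gamma(y))\bigr)=x+y+xy\,G^\ell(x,y).
\]
The ideal $I$ is the smallest ideal modulo which the inverse for $F^\ell$ is $x\mapsto-x$. Let $I'\supset I$ be the ideal of $\LL[\bt]$ generated by the coefficients of $G^\ell$. It is the smallest ideal modulo which $\ell$ is a logarithm of $F$.

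\begin{prop}\label{p:twist}
The operation $S$ induces isomorphisms
\begin{align*}
\Omega_*(Y)\otimes_\LL(\LL[\bt]/I)&\;\cong\;\bigl(\Omega_*(Y)\otimes_\LL\Lodd\bigr)[\bt],\\
\Omega_*(Y)\otimes_\LL(\LL[\bt]/I')&\;\cong\;\CH_*(Y)[\bt].
\end{align*}
Both send $\Phi[X,D]$ to $f_*\tau(\Tlog_X)$.
\end{prop}

\begin{proof}
The map $S-\mathrm{id}$ preserves total degree and strictly raises the degree in $\bt$. Since $\Omega_m(Y)=0$ for $m<0$, it is nilpotent in each total degree. So $S$ is bijective. It is a ring automorphism of $\LL[\bt]$, and on $\Omega_*(Y)[\bt]$ it is semilinear for this automorphism.

Let $SF$ be the series obtained by applying $S$ to the coefficients of $F$. Apply ($\Omega$3) to $c_1(\cO(1,1))=F(u,v)$ on $\PP^a\times\PP^b$, for all $a$ and $b$. This gives $(SF)(\gamma(u),\gamma(v))=\gamma(F(u,v))$. As $S$ fixes the coefficients of $\ell$ and $\gamma$, we get $S(F^\ell)=F$. Therefore $S(I)$ is generated by the coefficients of $u+\bar u$, and $S(I')$ is generated by the $a_{ij}$. The two isomorphisms follow, the second by Theorem \ref{t:LP}.

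Finally, $\varphi(\gamma(u))=\gamma(u)/u=1/\tau(u)$. By ($\Omega$3),
\[
S\Bigl(f_*\prod_i\varphi(u_i)\Bigr)=f_*\Bigl(\tau(T_X)\prod_i\tau(u_i)^{-1}\Bigr).
\]
This equals $f_*\tau(\Tlog_X)$, because $T_X-\Tlog_X=\sum_i(\cO(D_i)-\cO)$ in $K^0(X)$.
\end{proof}

Theorem \ref{t:A} follows from Theorem \ref{t:quillen} and the first isomorphism of Proposition \ref{p:twist}.

\section{The logarithmic cobordism ring and its invariants}

Choose homogeneous polynomial generators $x_1,x_2,\dots$ of $\LL=MU_*$. Let $s_i$ denote the $i$-th power sum of the Chern roots. By Milnor's criterion, $s_i(x_i)=\pm p$ if $i+1$ is a power of a prime $p$, and $s_i(x_i)=\pm1$ otherwise. We refer to \cite{St} for this and for the other classical facts about bordism used below.

\begin{prop}\label{p:odd}
We have $\Lodd=\ZZ[x_i:i\ne2^k-1]/(2x_i:i\text{ odd})$. The forgetful map $MU_*\to MSO_*$ factors through an injection of $\Lodd$.
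\end{prop}

\begin{proof}
Inversion is an automorphism of $F$, so $F(-u,-v)=-F(u,v)$ over $\Lodd$. Hence $2a_{ij}=0$ whenever $a_{ij}$ has odd degree. The $a_{ij}$ generate $\LL$, so the ideal $J\subset\Lodd$ generated by the elements of odd degree is killed by $2$.

Over the quotient $\ZZ[x_2,x_4,\dots]$ of $\LL$ by its elements of odd degree, the series $F$ is odd. There $F(u,-u)=-F(-u,u)=-F(u,-u)$, so $F(u,-u)=0$ and $\bar u=-u$. It follows that $\Lodd/J=\ZZ[x_2,x_4,\dots]$. As groups we therefore have
\[
\Lodd=\ZZ[x_2,x_4,\dots]\oplus J,\qquad\Lodd/2=\mathbb F_2[x_2,x_4,\dots]\oplus J.
\]
The ring $\Lodd/2$ classifies formal group laws over $\mathbb F_2$-algebras with $F(u,u)=0$. By \cite{Qu} it is the unoriented bordism ring, which is polynomial with one generator in each degree $i\neq2^k-1$. The $x_i$ in these degrees span the indecomposables, so they are polynomial generators. Thus $J$ has a basis consisting of the monomials in them which involve an odd index. This proves the presentation.

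Dualizing a complex line bundle reverses its orientation, so $\bar u=-u$ in $MSO$-theory. This gives the map $\Lodd\to MSO_*$. The number $s_{2i}(x_{2i})$ is a nonzero Pontryagin number, so Pontryagin numbers separate the elements of $\ZZ[x_2,x_4,\dots]$. They vanish on $J$. For $i\ne2^k-1$ the number $s_i(x_i)$ is odd, so Chern numbers modulo $2$ separate the elements of $J$. These are Stiefel--Whitney numbers. Injectivity follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Theorem \ref{t:A} gives $\Lambda\cong\Lodd[\bt]$, and Proposition \ref{p:odd} gives the presentation.

A smooth projective toric variety $X$ with its full toric boundary has trivial $\Tlog_X$, so it maps to $[X]\in\Lodd$. Such varieties generate $\LL$ by \cite{SU}. Let $\alpha_n$ be the class of $\PP^n$ with $n$ coordinate hyperplanes. Its logarithmic tangent bundle is stably equivalent to $\cO(1)$, so
\begin{equation}\label{e:alpha}
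\alpha_n\longmapsto t_n+t_{n-1}[\PP^1]+\dots+[\PP^n].
\end{equation}
These elements generate $\Lodd[\bt]$ over $\Lodd$. Hence toric pairs generate $\Lambda$.

Since $MSO$ is complex oriented, $MSO_*(BU)=MSO_*[\bt]$, and a manifold $X$ with a stable complex bundle $V$ corresponds to $\int_X\tau(V)$. The bordism class of $(X,\Tlog_X)$ is thus the image of $[X,D]$ under $\Lambda\cong\Lodd[\bt]\to MSO_*[\bt]$. This map is injective by Proposition \ref{p:odd}.
\end{proof}

\begin{cor}\label{c:num}
Every homomorphism $\olog_n\to\QQ$ has the form
\[
[X,D]\longmapsto\int_XQ\bigl(c_1(\Tlog_X),c_2(\Tlog_X),\dots;\delta_2,\delta_4,\dots\bigr)
\]
for a unique polynomial $Q$ of weighted degree $n$, and every such $Q$ occurs. These numbers, together with the mixed Chern numbers of $T_X$ and $\Tlog_X$ modulo $2$, determine the class of $(X,D)$.
\end{cor}

\begin{proof}
The injection $\olog_n\to MSO_{2n}(BU)$ is a rational isomorphism, because $MSO_*\otimes\QQ=\QQ[x_2,x_4,\dots]$. The rational dual of its target is $H^{2n}(BSO\times BU;\QQ)$. This is the space of polynomials of degree $n$ in the classes $s_{2m}(T_X)$ and $c_i(\Tlog_X)$. Now substitute $s_{2m}(T_X)=s_{2m}(\Tlog_X)+\delta_{2m}$. Since $H_*(BU;\ZZ)$ has no torsion, classes in $MSO_*(BU)$ are determined by their Pontryagin and Stiefel--Whitney numbers \cite[\S17]{CF}. This gives the last assertion.
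\end{proof}

\begin{eg}
The ring $\olog_*$ has no torsion below dimension five, and the torsion subgroup of $\olog_5$ is $\ZZ/2$. Let $X$ be the blow-up of $\PP^5$ along a coordinate plane, with hyperplane class $H$ and exceptional divisor $E$. Then
\[
s_5(X)=3(H-E)^5+3H^5+E^5=0+3+6
\]
is odd. So $X$ with its full toric boundary represents the element of order two.
\end{eg}

\begin{rem}
The invariants of \cite[Theorem 5.1]{Gu} are the integrals of $c_\lambda(\Tlog_X)$ against monomial symmetric functions $m_\nu(D_1^2,\dots,D_r^2)$, where all parts of $\nu$ are equal. By Corollary \ref{c:num}, a basis of all invariants is obtained by allowing every partition $\nu$. The two lists agree for $n\le5$. From dimension six on, the list in \cite[Theorem 5.2]{Gu} must be enlarged. The first missing invariant is $\sum_{i\ne j}D_i^4D_j^2$.
\end{rem}

\section{Log modifications and semistable degenerations}

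Let $\omega'_*(Y)$ be the quotient of $\olog_*(Y)$ by those modification relations in which the center is the intersection of exactly two boundary components. We first show that these relations already force $\ell$ to be a logarithm.

\begin{prop}\label{p:log}
Under the identification $\Lambda=R$, the ideal $I'$ annihilates $\omega'_*(Y)$.
\end{prop}

\begin{proof}
Let $K$ be the kernel of $R=\Lambda\to\omega'_*(\pt)$. The product of one of our modifications with any pair is a modification of the same kind. So $K$ is an ideal which annihilates $\omega'_*(Y)$. We must show that it contains the coefficients of $G^\ell$.

Let $Z=\PP^a\times\PP^b$, with line bundles $N_1=\cO(1,0)$ and $N_2=\cO(0,1)$ of classes $u$ and $v$. Let $\pi\colon V\to Z$ be the projective completion of $N_1\oplus N_2$. Give it the boundary $H=H_0+H_1+H_2$, where $H_0$ is the divisor at infinity and, for $i=1,2$, the divisor $H_i$ is the zero locus of the coordinate in $N_i$.

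Let $X=P(N_1)\times_ZP(N_2)$, and let $D$ be the sum of its two zero divisors, which meet in $Z$. Consider $\Bl_{Z\times0}(X\times\PP^1)$, with $\cD$ the strict transform of $D\times\PP^1$. As in \cite[\S6]{Gu}, this double point degeneration gives
\[
[X,D]=[X',D']+[V,H],
\]
where $(X',D')$ is the modification along $Z$. Hence $[V,H]\in K$.

We compute $\Phi[V,H]$ over the base $Z$. Let $h_i$ be the class of $H_i$, and put
\[
\varphi_H=\varphi(h_0)\varphi(h_1)\varphi(h_2),\qquad g=\pi_*\varphi_H\in R[u,v]/(u^{a+1},v^{b+1}).
\]
These classes are compatible with restriction to linear subspaces, so they define a series $g(u,v)$ over $R$. All its integrals lie in $K$. By ($\Omega$2), so do its coefficients.

Put $y_i=\ell(h_i)$, so that $y_i\varphi(h_i)=h_i$. Then $\pi_*(y_i\varphi_H)$ is the value of $\Phi$ on $H_i$ with its induced boundary. This pair is a $\PP^1$-bundle over $Z$ with two disjoint sections, so \eqref{e:tube} gives
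\begin{equation}\label{e:vanish}
\pi_*(y_i\varphi_H)=0.
\end{equation}
We have $h_1=F(h_0,u)$ and $h_2=F(h_0,v)$. Since $\ell$ is odd over $R$, the first equation gives
\begin{equation}\label{e:lu}
\ell(u)=F^\ell(y_1,-y_0)=y_1-y_0-y_0y_1G^\ell(y_1,-y_0).
\end{equation}
Moreover $y_0y_1\varphi_H=h_0h_1\varphi(h_2)$. On the section $H_0\cap H_1$ of $\pi$ we have $h_2=0$, and hence $h_0=\bar v$ and $h_1=F(u,\bar v)$. Multiply \eqref{e:lu} by $\varphi_H$, push forward, and use \eqref{e:vanish}. We obtain
\[
\ell(u)\,g(u,v)=-G^\ell\bigl(\ell(F(u,\bar v)),\ell(v)\bigr).
\]
The substitution on the right is an invertible change of variables. So the coefficients of $G^\ell$ lie in $K$.
\end{proof}

\begin{prop}\label{p:snc}
The map $\olog_*(Y)\to\osnc_*(Y)$ factors through $\omega'_*(Y)$.
\end{prop}

\begin{proof}
Let $D_1,D_2$ be distinct components of $D$, and let $(X',D')$ be the modification of $(X,D)$ along $D_1\cap D_2$. Take $W=\Bl_{D_1\times0}(X\times\PP^1)$, with $\cD$ the preimage of $(D-D_1)\times\PP^1$. Its special fiber is $X+B$, where $B$ is the exceptional divisor. Its relation is
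\[
[X,D-D_1]=[X,D]+[B,\partial B].
\]
Let $\cD_2$ be the preimage of $D_2\times\PP^1$. Blow up $W$ along the stratum $B\cap\cD_2$, and replace $\cD$ by its strict transform. The general fiber is unchanged. The only component of $W_0$ containing a component of the center is $B$, so the new special fiber is reduced. Thus we have a semistable degeneration.

Its special fiber has three parts. The strict transform of $X$ is the pair $(X',D')$. The strict transform of $B$ is isomorphic to $(B,\partial B)$, since the center is a divisor in $B$. The exceptional divisor is a $\PP^1$-bundle over the center. Its boundary consists of two disjoint sections and a divisor pulled back from the center, so its class is zero by \eqref{e:tube}. The new relation therefore reads $[X,D-D_1]=[X',D']+[B,\partial B]$. Subtracting gives $[X',D']=[X,D]$ in $\osnc_*(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
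Let $c\colon\olog_*(Y)\to\CH_*(Y)[\bt]$ be the map $[X,D]\mapsto f_*(\tau(\Tlog_X)\cap[X])$. Under a modification, $\Tlog_X$ pulls back to $\Tlog_{X'}$. So $c$ factors through $\omod_*(Y)$.

For a semistable degeneration, consider the bundle $T_W(-\log(\cD+W_0+W_\zeta))$. By the residue sequence, its restriction to $W_\zeta$ or to any $A_i$ is an extension of the logarithmic tangent bundle of that pair by $\cO$. Since $[W_\zeta]=\sum_i[A_i]$ in $\CH_*(W)$, the map $c$ also factors through $\osnc_*(Y)$.

By Theorem \ref{t:quillen} and Propositions \ref{p:log} and \ref{p:snc}, for $\bullet=\mathrm{mod}$ and for $\bullet=\mathrm{snc}$ we have maps
\[
\Omega_*(Y)\otimes_\LL(\LL[\bt]/I')\twoheadrightarrow\omega'_*(Y)\twoheadrightarrow\omega^\bullet_*(Y)\xrightarrow{\ c\ }\CH_*(Y)[\bt].
\]
The composite is the second isomorphism of Proposition \ref{p:twist}. Hence all three maps are isomorphisms.
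\end{proof}

\begin{cor}\label{c:rat}
The map $\Omega_*(Y)_\QQ\to\omod_*(Y)_\QQ\cong\CH_*(Y)_\QQ[\bt]$ is an isomorphism for every $Y$.
\end{cor}

\begin{proof}
We have shown that $\omod_*(Y)=\Omega_*(Y)\otimes_\LL\ZZ[\bt]$, where the map $\LL\to\ZZ[\bt]$ lists the Chern numbers of a variety. This map is a rational isomorphism.
\end{proof}

For $Y=\pt$ this is \cite[Theorem 6.2]{Gu}. Integrally, the image of $\LL$ in $\omod_*(\pt)$ has index $2$, $12$ and $96$ in dimensions one, two and three.

One can go further and remember only the interior $X\setminus D$. The Chern--Schwartz--MacPherson class is then the universal additive invariant.

\begin{cor}
The quotient of $\olog_*(Y)$ which identifies pairs whose interiors are isomorphic over $Y$ is $\CH_*(Y)[t_1]$. The class of $(X,D)$ is $\sum_it_1^i\,f_*(c_i(\Tlog_X)\cap[X])$.
\end{cor}

\begin{proof}
This group is a quotient of $\omod_*(Y)=\CH_*(Y)[\bt]$. By \eqref{e:alpha}, the class $\alpha_n$ equals $t_n$ in $\omod_*(\pt)$. Its interior is $\mathbb A^1\times\mathbb G_m^{n-1}$, which is also the interior of $(\PP^1,\infty)\times(\PP^1,0+\infty)^{n-1}$. For $n\ge2$ the latter pair has class zero by \eqref{e:tube}. So $t_2,t_3,\dots$ annihilate the quotient.

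Conversely, $c(\Tlog_X)\cap[X]$ is the Chern--Schwartz--MacPherson class of the function $1_{X\setminus D}$, by \cite{Al}. By functoriality \cite{Mac}, its push-forward to $Y$ depends only on $X\setminus D\to Y$. So there are no other relations.
\end{proof}

\section{Cycle-valued invariants and DT theory}

Theorem \ref{t:D} follows from our computation of $\olog_*(Y)$ and a rigidity property of Chow groups.

\begin{lem}\label{l:rigid}
Let $\lambda\colon\CH_i(Y)\to\CH_d(Y)_\QQ$ be homomorphisms, defined for all projective $Y$, which commute with push-forward. Then $\lambda=0$ if $i\ne d$, and $\lambda$ is multiplication by a rational number if $i=d$.
\end{lem}

\begin{proof}
If $d>i$ then $\lambda[\PP^i]=0$. Otherwise write $\lambda[\PP^i]=r[\PP^d]$ in $\CH_d(\PP^i)_\QQ$. Pushing forward along the map which squares the coordinates gives $2^ir=2^dr$. After subtracting $r\cdot\mathrm{id}$ when $i=d$, we may thus assume that $\lambda[\PP^i]=0$.

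Let $Z$ be an integral projective variety of dimension $i$. Choose a finite surjection $Z\to\PP^i$. Let $Z'$ be the normalization of $Z$ in a Galois closure of the extension of function fields, with group $\Gamma$. Then $Z'/\Gamma=\PP^i$, so push-forward identifies $\CH_d(Z')_\QQ^\Gamma$ with $\CH_d(\PP^i)_\QQ$ by \cite[Example 1.7.6]{Fu}. The class $\lambda[Z']$ is $\Gamma$-invariant and pushes forward to $|\Gamma|\lambda[\PP^i]=0$. So it vanishes. Pushing it forward to $Z$ gives $\lambda[Z]=0$. Push-forwards of such fundamental classes generate $\CH_i(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:D}]
Let $\mathcal V$ be the vector space of all invariants $\xi$ as in the statement. Each $\xi$ defines homomorphisms
\[
\olog_n(Y)\to\CH_d(Y)_\QQ,\qquad[f\colon X\to Y,D]\mapsto f_*\xi(X,D),
\]
for projective $Y$. They commute with push-forward, and they determine $\xi$, as we see by taking $f=\mathrm{id}$. Corollary \ref{c:rat} gives an $\LL$-linear isomorphism $\Omega_*(Y)_\QQ\cong\CH_*(Y)\otimes\LL_\QQ$. With Theorem \ref{t:quillen} it yields
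\[
\olog_n(Y)_\QQ\;\cong\;\bigoplus_i\CH_i(Y)\otimes(\Lambda_{n-i})_\QQ,
\]
compatibly with push-forward. By Lemma \ref{l:rigid}, our homomorphisms vanish on the summands with $i\neq d$. On the remaining summand they are given by a linear functional on $(\Lambda_{n-d})_\QQ$. Hence $\dim\mathcal V\le\dim(\Lambda_{n-d})_\QQ$.

Next, each polynomial $Q$ of degree $n-d$ defines an element of $\mathcal V$. Indeed, consider a double point degeneration with $W_0=A+B$. We saw in the proof of Theorem \ref{t:C} that the logarithmic Chern classes of $W_\zeta$, $A$ and $B$ are restrictions of common classes on $W$. The same holds for $\delta_{2m}$, which is the restriction of $A^{2m}+\sum_i\cD_i^{2m}$. This is because the divisor class $A$ restricts to zero on $W_\zeta$, and it agrees with $-B$ on both $A$ and $B$. The relation then follows from $[W_\zeta]=[A]+[B]$.

Finally, let $(X,D)$ have dimension $n-d$. Evaluating $Q$ on $(\PP^d,\emptyset)\times(X,D)$ and pushing forward to $\PP^d$ gives $(\int_XQ)[\PP^d]$. By Corollary \ref{c:num}, the polynomials $Q$ therefore inject into $\mathcal V$, and they form a space of dimension $\dim(\Lambda_{n-d})_\QQ$. So they exhaust $\mathcal V$.
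\end{proof}

\begin{cor}\label{c:degree}
Two invariants as in Theorem \ref{t:D} with $d=0$ are equal if they have the same degree on every pair.
\end{cor}

\begin{proof}
Their difference is given by a polynomial $Q$ of degree $n$ whose integrals all vanish. By Corollary \ref{c:num}, $Q=0$.
\end{proof}

We now return to threefolds. The universal subscheme $\mathcal Z$ is finite and flat of degree $n$ over $\Hilb^n(X,D)$. It maps to $X$ through the contraction of the universal expansion. Calling these two maps $\mu$ and $\nu$, we have
\[
z_n(X,D)=\nu_*\mu^*[\Hilb^n(X,D)]^{\vir}\in\CH_0(X)_\QQ.
\]
Put $z(X,D)=\sum_nz_n(X,D)q^n$. Then $\deg z(X,D)=q\frac{d}{dq}\mathsf Z(X,D)$.

We use the cycle-theoretic degeneration formula of Maulik--Ranganathan \cite{MR23} in curve class zero. For $\cD=\emptyset$ it is due to Li--Wu \cite{LW}, and its numerical form is the one used in \cite{Gu}. Let $W$ be a logarithmic double point degeneration of projective threefold pairs with $W_0=A+B$. Choose an open set $U\subset\PP^1$, containing $0$ and $\zeta$, such that all strata of $(W,\cD)$ are smooth over $U\setminus\{0\}$. The formula provides a proper family of logarithmic Hilbert schemes of $n$ points over $U$, with a virtual class of dimension one and a universal subscheme mapping to $W$, such that the following hold.
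\begin{enumerate}
\item Over $\zeta$ the virtual class restricts to $[\Hilb^n(W_\zeta,\partial W_\zeta)]^{\vir}$.
\item Over $0$ it restricts to the sum, over $n_1+n_2=n$, of the images of
\[
[\Hilb^{n_1}(A,\partial A)]^{\vir}\times[\Hilb^{n_2}(B,\partial B)]^{\vir}
\]
under disjoint union of subschemes.
\end{enumerate}
As usual, the moduli spaces are taken up to logarithmic modification. This does not affect the push-forwards we consider.

\begin{proof}[Proof of Theorem \ref{t:E}]
Pull the virtual class of the family back to the universal subscheme and push it forward to $W|_U$. Extend the resulting one-cycle to $W$ by taking its closure. Its intersections with $W_\zeta$ and with $W_0$ are rationally equivalent in $W$. By (1) and (2), we obtain in $\CH_0(W)_\QQ[[q]]$ the identity
\[
z(W_\zeta,\partial W_\zeta)=z(A,\partial A)\,\mathsf Z(B,\partial B)+\mathsf Z(A,\partial A)\,z(B,\partial B).
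\]
Taking degrees in (1) and (2) gives $\mathsf Z(W_\zeta,\partial W_\zeta)=\mathsf Z(A,\partial A)\,\mathsf Z(B,\partial B)$. Dividing, we see that $z/\mathsf Z$ satisfies the double point relation. The same two product formulas hold for a disjoint union of pairs. Thus each coefficient of $z/\mathsf Z$ is an invariant as in Theorem \ref{t:D}, with $n=3$ and $d=0$.

Each coefficient of
\[
\Bigl(q\frac{d}{dq}\log M(-q)\Bigr)\cdot c_3(\Tlog_X\otimes\Klog_X)\cap[X]
\]
is also such an invariant. The degree of $z/\mathsf Z$ is $q\frac{d}{dq}\log\mathsf Z$, so by Theorem \ref{t:guzman} the two series have the same degree on every pair. By Corollary \ref{c:degree} they are equal.
\end{proof}

\begin{rem}
By Theorem \ref{t:B} and \eqref{e:alpha}, the group $\olog_3$ is free of rank four. A basis consists of the toric pairs $\alpha_1^3$, $\alpha_1\alpha_2$, $\alpha_3$ and $\alpha_1\cdot[\PP^2,\partial\PP^2]$, where $\partial\PP^2$ is the full toric boundary. So an invariant of threefold pairs which satisfies the double point relation, with values in any abelian group, is determined by four toric evaluations. For $\mathsf Z$ these are $M(-q)^{-2}$, $M(-q)^{-1}$, $1$ and $1$.
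\end{rem}

\end{document}
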